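# Fluctuation Exponents for Euclidean First-Passage Percolation in Low and High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Euclidean first-passage percolation model of Howard and Newman, a jump between two points $q,q'$ of a Poisson process on $\mathbb R^d$ costs $|q-q'|^\alpha$, with $\alpha>1$. Those authors bounded the fluctuation exponents of the metric and of its geodesics by $\chi\le 1/2$ and $\xi\le 3/4$. We prove that $\chi\le d^{-1/10}$ and $1/2\le\xi\le(1+d^{-1/10})/2$ for all large $d$, so that $\chi\to0$ and $\xi\to1/2$ as $d\to\infty$. We also prove that in every dimension $d\ge2$ the exponents lie below $1/2$ and $3/4$, by a margin that depends on neither $d$ nor $\alpha$.

## 0. Introduction

In first-passage percolation (FPP), the passage time between points at distance $\ell$ is expected to fluctuate by about $\ell^\chi$, and the optimal path to stray by about $\ell^\xi$ from a straight line. The exponents should depend only on the dimension. The predicted planar values are $\chi=1/3$ and $\xi=2/3$, and they are expected to decrease to $0$ and $1/2$ as the dimension grows. Rigorous upper bounds have stayed at $1/2$ and $3/4$ or, very recently and for some models, an unspecified distance below them.

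This paper establishes the predicted high-dimensional limits for the Euclidean models of [HoN1, HoN2], in which a sequence of Poisson points $q_1,\dots,q_k$ has cost
$$\sum_{j=1}^{k-1}|q_j-q_{j+1}|^\alpha. \tag{0.1}$$

The mechanism is as follows. Tilt the law of the environment by $e^{-\lambda T}$, where $T$ is the passage time. Symmetry shows that the geodesic is then at most as spread out as a Brownian motion with diffusivity $1/\lambda$. We show that this bound is nearly attained wherever the tilt carries entropy. In high dimension, a slight increase of $\lambda$ must therefore contract the geodesic in very many directions at once, which is expensive in entropy. So the entropy grows like a large power of $\lambda$, and that power is essentially $1/\chi$.

Section 1 reviews earlier work and states the results. Section 2 formulates a theorem about directed paths and derives the results for Euclidean FPP. That theorem is proved for large dimensions in Section 3 and for all dimensions in Section 4. Section 5 contains the deferred lemmas.

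## 1. Passage Times and Geodesics

### 1.1 Euclidean FPP

Fix $d\ge2$ and $\alpha>1$. Let $Q$ be a unit-intensity Poisson process on $\mathbb R^d$, and let $q(x)$ be the particle nearest to $x$. The passage time $T(x,y)$ is the least cost (0.1) of a sequence of particles from $q(x)$ to $q(y)$. It is a pseudometric whose law is invariant under rigid motions. The minimizing sequence $M(x,y)$ is a.s. unique. It is called the geodesic, and its consecutive pairs are its *links*.

Put $T_\ell=T(0,\ell e_1)$ and $\mu=\lim ET_\ell/\ell\in(0,\infty)$. Let $\mathcal D_\ell$ be the largest distance from a particle of $M(0,\ell e_1)$ to the segment $[0,\ell e_1]$. We define
$$\chi=\inf\{s\ge0:\operatorname{Var}T_\ell=O(\ell^{2s})\},\qquad \xi=\inf\{s:P[\mathcal D_\ell>\ell^s]\to0\}.$$

The closed ball of radius $R$ about the origin is $B(R)$. Events indexed by $\ell$ hold *with overwhelming probability* (w.o.p.) if they fail with probability at most $C\exp(-\ell^c)$ for some $c,C>0$. We use two estimates from [HoN2], namely Theorem 2.2 and (5.5) in the arXiv numbering. For every $\eta>0$, w.o.p.,
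$$|T_\ell-\mu\ell|\le\ell^{1/2+\eta}, \tag{1.1}$$
$$\text{every geodesic link with an endpoint in }B(\ell)\text{ has length at most }\ell^\eta. \tag{1.2}$$

### 1.2 Previous Results

Howard and Newman [HoN2] proved $\operatorname{Var}T_\ell\le C\ell$ and $\xi\le3/4$. Bernstein, Damron and Greenwood [BDG], adapting [BKS], improved the variance bound to $C\ell/\log\ell$. Damron and Wang [DW] sharpened the bound on $ET_\ell-\mu\ell$ at the level of logarithms. In the other direction, Howard [Ho] proved $\xi\ge1/(d+1)$. Licea, Newman and Piza [LNP] obtained the lower bound $1/2$ for a different exponent, defined through nearly optimal point-to-hyperplane paths on the lattice.

The closest work concerns metrics given by a bounded, isotropic random density with finite range of dependence. Basu, Sidoravicius and Sly [BSS1, BSS2] introduced an induction on scales and obtained $\chi<1/2$ for a class of such metrics in the plane. Armstrong and Bou-Rabee [ABR] gave a simpler proof that works in every dimension. In both results the saving is unspecified, and neither covers the model (0.1).

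Two questions therefore remained for this model.

- **Question 1.** Is $\chi<1/2$?
- **Question 2.** Do $\chi\to0$ and $\xi\to1/2$ as $d\to\infty$?

The limit for $\xi$ is part of a conjecture recorded in Subsection 2.2 of [HoN2]. We know of no FPP model on $\mathbb R^d$ or $\mathbb Z^d$ for which Question 2 had been answered. See [Al] for conditional results in high dimensions, and [BK] for a polymer studied after the dimension has been sent to infinity.

### 1.3 New Results

The answer to both questions is yes.

**Theorem 1.1.** *There are numbers $\chi_d>0$, $d\ge2$, with*
$$\sup_d\chi_d<\tfrac12\qquad\text{and}\qquad\chi_d\le d^{-1/10}\ \text{ for all large }d,$$
*such that for every $d\ge2$ and $\alpha>1$, w.o.p.,*
$$|T_\ell-\mu\ell|\le\ell^{\chi_d}.$$
*In particular, $\operatorname{Var}T_\ell\le C\ell^{2\chi_d}$ and $|ET_\ell-\mu\ell|\le C\ell^{\chi_d}$ for $\ell\ge1$.*

**Theorem 1.2.** *For every $d\ge2$ and $\alpha>1$, w.o.p. $\mathcal D_\ell\le\ell^{(1+\chi_d)/2}$. Moreover, a.s. for all large $s$,*
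$$B\big((s-s^{\chi_d})/\mu\big)\subset\{x:T(0,x)\le s\}\subset B\big((s+s^{\chi_d})/\mu\big).$$

**Theorem 1.3.** *For every $d\ge2$ and $\alpha>1$ there is $c>0$ such that $P[\mathcal D_\ell\ge c\sqrt\ell\,]\ge c$ for all large $\ell$.*

Thus $\chi\le\chi_d$ and $1/2\le\xi\le(1+\chi_d)/2$, and the limits in Question 2 hold uniformly in $\alpha$.

These results fall short of the full conjectures. In low dimensions our saving is tiny, and we do not approach $\chi=1/3$ for $d=2$. The power $1/10$ is not optimal, and numerical work suggests decay like $1/d$ [KK]. We prove neither monotonicity in $d$ nor anything about whether $\chi$ vanishes for some finite $d$.

Several ideas are borrowed. The decomposition into slabs and the induction on scales come from [BSS1, BSS2]. Inducting on an exponential moment, and restoring it by interpolation with a crude bound as in Lemma 2.3, is the scheme of [ABR]. Shear invariance is a standard tool (see [BCK]). Comparing two opposite deformations is a device from proofs of the Mermin–Wagner theorem [P], and Lemma 3.2 is a form of Gaussian domination [FSS]. The principle that fluctuations force wandering underlies the scaling relation proved in [C, AD]. The main new ingredient here is Proposition 3.1.

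## 2. Fluctuation Results for a Directed Model

The letters $c$ and $C$ denote positive constants that may change from line to line. They are absolute in Subsections 2.1–2.2, in Section 3, and in the proofs of Lemmas 2.2 and 2.3. In Section 4 they may depend on the dimension. In statements about $T$ they may depend on all fixed parameters.

### 2.1 The Directed Model

Fix $m\ge1$ and a power of two $K$. Let $\omega_1,\dots,\omega_K$ be i.i.d. homogeneous Poisson processes on $[0,1]\times\mathbb R^m$.

**Definition.** A *directed model* is a family $V_j(x,y)=V(\omega_j;x,y)\in[-1,1]$, where $V$ is measurable, is continuous in $(x,y)\in\mathbb R^m\times\mathbb R^m$, and has the following properties.

- **(D1)** $V(\omega;x,y)$ depends only on the points of $\omega$ in the tube $\{(t,z):|z-(1-t)x-ty|\le1\}$.
- **(D2)** It is unchanged when $\omega$, $x$ and $y$ are translated by the same vector of $\mathbb R^m$.
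- **(D3)** If $u,v\in B(K^3)$, then $V_1$ can be coupled with a copy $V'$ of itself so that $|V_1(x+u,y+v)-V'(x,y)|\le1/K$ for all $x,y\in B(K^3)$.

An interval $I=(s,t]$ with integer ends consists of the steps $s+1,\dots,t$. It is *dyadic* if $|I|=t-s$ is a power of two dividing $s$. A path on $I$ is a sequence $\gamma_s,\dots,\gamma_t\in\mathbb R^m$, interpolated linearly. With $\nabla_j\gamma=\gamma_j-\gamma_{j-1}$, its cost is
$$H(\gamma)=\sum_{j\in I}\Big(V_j(\gamma_{j-1},\gamma_j)+\tfrac12|\nabla_j\gamma|^2\Big).$$
Let $G_I(x,y)$ be the least cost of a path on $I$ from $x$ to $y$, and put
$$W_I(x,y)=G_I(x,y)-\frac{|x-y|^2}{2|I|}.$$

Write $\bar\gamma$ for $\gamma$ minus the straight path with the same endpoints. Then $W_I$ is the minimum of $\sum_j(V_j(\gamma_{j-1},\gamma_j)+\frac12|\nabla_j\bar\gamma|^2)$. Hence $|W_I|\le|I|$, and minimizers satisfy $|\bar\gamma_t|\le|I|$. If $I_1,I_2$ are the two halves of $I$, then
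$$W_I(x,y)=\min_z\Big[W_{I_1}(x,z)+W_{I_2}(z,y)+\frac{2}{|I|}\Big|z-\frac{x+y}2\Big|^2\Big]. \tag{2.1}$$

For a deterministic path $g$, define the sheared potential $V^g_j(x,y)=V_j(x+g_{j-1},y+g_j)$. The cost of $\gamma-g$ in $V^g$ is
$$H(\gamma)-\sum_j\nabla_j\gamma\cdot\nabla_jg+\tfrac12\sum_j|\nabla_jg|^2. \tag{2.2}$$
Applying (D3) independently at each step gives the following property.

**(S)** *If $g$ stays in $B(K^3)$, then $V^g$ can be coupled with a copy of $V$ so that the two costs of any path on $I$ in $B(K^3)$ differ by at most $|I|/K\le1$.*

For affine $g$, this says that $W_I(x_0+\cdot,y_0+\cdot)$ is within $1$ of a copy of $W_{(0,|I|]}$ on $B(K^2)^2$, whenever $x_0,y_0\in B(K^2)$.

Let $W_n=W_{(0,n]}(0,0)$, and let $\nu_n$ be a median of $W_n$.

**Theorem 2.1.** *For each $m\ge1$ there are $\beta\in(0,\frac12)$, $A$ and $K_0$ such that, in every directed model with $K\ge K_0$ and for every power of two $n\in[2,K]$,*
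$$E\exp\frac{|W_n-\nu_n|}{An^\beta}\le e^m,\qquad|\nu_n-2\nu_{n/2}|\le CmAn^\beta.$$
*For all large $m$ one may take $\beta=\frac12m^{-1/10}$.*

### 2.2 The Induction on Scales

Given $\beta\in(0,\frac12)$ and $A\ge10$, put
$$a(n)=An^\beta,\qquad w(n)=\sqrt{m\,n\,a(n)}.$$
The scales $n$ and $N$ are powers of two not exceeding $K$, and $K$ is taken large compared with all other parameters. The induction hypothesis is
$$E\,e^{Y_n/a(n)}\le e^m,\qquad\text{where }\ Y_n=\sup_{x,y\in B(w(n))}|W_{(0,n]}(x,y)-\nu_n|. \tag{H$_n$}$$
The next two lemmas are proved in Section 5.

**Lemma 2.2.** *Assume $(\mathrm H_n)$ for all $n<N$. There is a random variable $U\ge1$, with $P[U>u]\le e^{-mu}$ for $u\ge1$, that has the following properties. Put*
$$\Lambda(n,R)=U+\log(N/n)+\log(1+R/w(N)).$$
*Let $I\subset(0,N]$ be dyadic of length $n$, let $R\le K^2/2$, and let $x,y\in B(R)$.*

*(i) If $n<N$, then $|W_I(x,y)-\nu_n|\le Cm\,a(n)\Lambda(n,R)$.*

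*(ii) Every minimizer on $I$ from $x$ to $y$ satisfies $|\bar\gamma_t|\le Cw(n)\Lambda(n,R)^{1/2}$.*

*(iii) The restriction to $I$ of any minimizer for $W_N$ has diameter at most $Cw(n)(U+\log(N/n))^{1/2}$.*

**Lemma 2.3.** *There is an absolute constant $C_*$ with the following property. Assume $(\mathrm H_n)$ for all $n<N$, where $N\ge2$. Then $|\nu_N-2\nu_{N/2}|\le Cm\,a(N)$. If in addition $\log N\ge C_*/\beta^2$ and some number $c_N$ satisfies*
$$P\big[|W_N-c_N|>m\,a(N)/10\big]\le\exp(-C_*m/\beta^2), \tag{2.3}$$
*then $(\mathrm H_N)$ holds.*

Now $(\mathrm H_n)$ is automatic when $2n\le A$. To prove Theorem 2.1 it is therefore enough to find $\beta$ and $D$, with $\log D\ge C_*/\beta^2$, such that for $A=2D$ and $N>D$ the hypotheses $(\mathrm H_n)$, $n<N$, imply (2.3). This is done in Sections 3 and 4.

### 2.3 Proof of Theorems 1.1 and 1.2

Call $\sigma\in(0,\frac12]$ *admissible* if, for every $\eta>0$, w.o.p. $|T_\ell-\mu\ell|\le\ell^{\sigma+\eta}$. By (1.1), $\frac12$ is admissible. Take $\beta$ from Theorem 2.1 with $m=d-1$. We claim that
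$$\sigma>\beta\text{ admissible}\quad\Longrightarrow\quad\sigma'=\sigma-\tfrac\beta{50}(\sigma-\beta)\text{ admissible}. \tag{2.4}$$

Fix $0<\eta\le\beta/200$. Let $K$ be the largest power of two not exceeding $\ell^{\beta/50}$, and put
$$n=\ell/K,\qquad b=n^\sigma\ell^{2\eta},\qquad\rho=\sqrt{nb/\mu},\qquad t=n^{6\sigma/5}.$$
Here $n$ need not be an integer. For large $\ell$ we have $K^8b\le t$, $t=o(\rho)$ and $K^5b=o(n)$. Write $\mathcal R(x,y)=T(x,y)-\mu|x-y|$.

*Step 1: A directed model.* For $z,z'\in\mathbb R^d$ with $|z-z'|\ge n/2$, let $\mathcal C$ be the solid cylinder of radius $\rho/2$ whose axis is $[z,z']$ shortened by $3t$ at each end. Let $\bar z,\bar z'$ be the points of $[z,z']$ at distance $4t$ from its ends. Define $\Psi_0(z,z')$ to be $\mathcal R(\bar z,\bar z')/b$, computed from the particles in $\mathcal C$ alone and truncated to $[-1,1]$. Set it to $0$ if $\mathcal C$ contains no particle.

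Let $\Psi(z,z')$ be the average of $\Psi_0(z+h,z'+h')$ over $h,h'\in B(t)$. Then $\Psi$ is covariant under rigid motions, and for every configuration it is $C/t$-Lipschitz in $(z,z')$. Define
$$V_j(x,y)=\varphi(|x-y|)\,\Psi\big(((j-1)n,\rho x),(jn,\rho y)\big),$$
where $\varphi$ is a continuous cutoff equal to $1$ on $[0,4K^3]$ and to $0$ beyond $5K^3$.

The cylinders involved are tilted by an angle at most $\vartheta=CK^3\rho/n$, and $\vartheta\rho\le CK^3b=o(t)$. They therefore lie in the $j$-th slab, within transverse distance $\rho$ of the segment. Taking for $\omega_j$ the rescaled restriction of $Q$ to this slab gives (D1) and (D2).

For (D3), consider the rigid motion that rotates $e_1$ to the direction of $(n,\rho(v-u))$, within the plane these vectors span, and then translates by $(0,\rho u)$. For $x,y\in B(K^3)$, it sends $(0,\rho x)$ and $(n,\rho y)$ to within
$$C(\vartheta K^3\rho+n\vartheta^2)\le CK^6b$$
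of $(0,\rho(x+u))$ and $(n,\rho(y+v))$ respectively. Let $V'$ be computed from the preimage of $Q$ under this motion. The error in (D3) is then at most $CK^6b/t\le1/K$.

*Step 2: Comparison with $T$.* Work on the event of Lemma 5.1. Let $z,z'$ be the endpoints of a step with $x,y\in B(K)$.

By Lemma 5.1(ii), each geodesic $M(\bar z,\bar z')$ entering the average stays within $o(\rho)$ of the axis of its cylinder and overshoots its own endpoints by $o(t)$. So it lies in the cylinder. By Lemma 5.1(i), the truncation has no effect. Lemma 5.1(iii) then gives
$$|bV_j(x,y)-\mathcal R(z,z')|\le C\ell^\eta t^{2/3}\le b/K.$$
Also $\mu|z-z'|=\mu n+\frac b2|x-y|^2+O(K^4b^2/n)$. Consequently
$$T(z,z')=\mu n+b\Big(V_j(x,y)+\tfrac12|x-y|^2\Big)+O(b/K). \tag{2.5}$$

A minimizer for $W_K$ stays in $B(K)$. So (2.5) and the triangle inequality give $T_\ell\le\mu\ell+bW_K+Cb$.

Conversely, $M(0,\ell e_1)$ stays within $K\rho$ of the first axis, by Lemma 5.1(ii). For $0<j<K$, project its first particle with first coordinate at least $jn$ onto the hyperplane at $jn$. By Lemma 5.1(i), the passage time between the particle and its projection is at most $C\ell^{2\eta}\le Cb/K$. Summing (2.5) over consecutive projections gives the matching lower bound.

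The same argument applies with $K/2$ steps. Thus, w.o.p.,
$$|T_\ell-\mu\ell-bW_K|\le Cb,\qquad|T_{\ell/2}-\mu\ell/2-bW_{K/2}|\le Cb.$$

*Step 3: Centering.* Let $e(\ell)$ be a median of $T_\ell-\mu\ell$. We have $bK^{\beta+\eta}\le C\ell^{\sigma'+3\eta}$. Step 2 and Theorem 2.1 therefore give
$$|T_\ell-\mu\ell-e(\ell)|\le C\ell^{\sigma'+3\eta}\ \text{ w.o.p.},\qquad|e(\ell)-2e(\ell/2)|\le C\ell^{\sigma'+3\eta}.$$
Since $e(\ell)=o(\ell)$,
$$|e(\ell)|\le\sum_{i\ge1}2^{-i}|e(2^i\ell)-2e(2^{i-1}\ell)|\le C\ell^{\sigma'+3\eta}.$$
This proves (2.4).

Iterating (2.4) shows that $\beta$ is admissible. Choose $\chi_d\in(\beta,\frac12)$, taking $\chi_d=d^{-1/10}$ for large $d$. Only finitely many other dimensions remain, so $\sup_d\chi_d<\frac12$.

This gives the first assertion of Theorem 1.1. The moment bounds follow because
$$T_\ell\le\big(\ell+|q(0)|+|q(\ell e_1)-\ell e_1|\big)^\alpha.$$
Theorem 1.2 follows from Lemma 5.1 with $\sigma=\beta$ and $\eta$ small. Part (ii) bounds $\mathcal D_\ell$. Part (i), with the Borel–Cantelli lemma along $\ell=2^j$, gives the inclusions. ∎

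### 2.4 Proof of Theorem 1.3

Let $\mathcal S$ be the set of points at distance less than $h=\delta\sqrt\ell$ from the first axis, where $\delta$ is a small constant. Write $M=M(0,\ell e_1)$. We may assume that $P[M\not\subset\mathcal S]\le1/10$. Let $\Omega_0$ be the event that there are particles within $\ell/10$ of both $0$ and $\ell e_1$.

Let $g$ vanish off $[\ell/5,4\ell/5]$, equal $3h$ on $[2\ell/5,3\ell/5]$, and be linear in between. The maps $x\mapsto x\pm g(x_1)e_2$ preserve volume, so they send $Q$ to Poisson processes $Q_\pm$. They preserve $\Omega_0$, and on $\Omega_0$ they preserve the two end particles.

These maps send a link vector $e$ to $e\pm e'$ with $|e'|\le15\delta\ell^{-1/2}|e|$, and
$$|e+e'|^\alpha+|e-e'|^\alpha\le(2+C\delta^2/\ell)|e|^\alpha.$$
Let $\Gamma_\pm$ be the cost of the image of $M$ minus $T_\ell(Q_\pm)$. On $\Omega_0$ both are nonnegative, and equality in law gives $E[\Gamma_++\Gamma_-;\Omega_0]\le C\delta^2$.

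Now rename $Q_+$ as $Q$. With probability at least $2/3$, $\Omega_0$ occurs and there is a self-avoiding path $\pi$ between the end particles with two properties:

- its cost is at most $T_\ell+C\delta^2\le3\mu\ell$;
- its particles with $x_1\in[2\ell/5,3\ell/5]$ have $x_2>2h$.

Next we bound the number of links of $\pi$. The expected number of self-avoiding $k$-link paths starting in $B(\ell)$ with total length at most $\eta k$ is at most
$$C\ell^d\Big(e\int e^{-|x|/\eta}dx\Big)^k\le C\ell^d2^{-k}$$
for small $\eta$. So with probability tending to one, every such path with $k\ge\ell$ links has length above $\eta k$, and hence cost at least $\eta^\alpha k$. We may therefore also assume that $\pi$ has at most $C\ell$ links.

For suitable $c_1$ and $C_1$, the links of $\pi$ shorter than $c_1$ or longer than $C_1$ then have total length at most $\ell/20$. The first coordinate of $\pi$ crosses $[2\ell/5,3\ell/5]$. Hence $c\ell$ links of length in $[c_1,C_1]$ lie over this interval and have midpoints at mutual distance at least $1$.

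Inserting a point near one of these midpoints lowers the cost of $\pi$ by at least a constant $2c_2$. Neither $c_2$ nor the meaning of "near" depends on $\delta$. Choose $\delta$ with $C\delta^2\le c_2$. Then, with probability at least $1/2$, there is a set of volume $c\ell$ outside $\mathcal S$ such that adding any one of its points to $Q$ lowers $T_\ell$ by at least $c_2$.

On $\Omega_0\cap\{T_\ell\le3\mu\ell\}$, let $X$ count the particles outside $\mathcal S$, with $x_1\in[2\ell/5,3\ell/5]$, whose removal raises $T_\ell$ by at least $c_2$. Put $X=0$ otherwise. Mecke's formula gives $EX\ge c\ell$.

Each counted particle lies on $M$, between links $e,e'$ with $c_2\le2^\alpha(|e|^\alpha+|e'|^\alpha)$. Hence $X\le C\ell\,\mathbf 1\{M\not\subset\mathcal S\}$, and so $P[M\not\subset\mathcal S]\ge c$. ∎

## 3. Proof of Theorem 2.1 for Large $m$

In a directed model, let $F\in[-K,K]$ be the least cost of a path on $(0,K]$ that starts at $0$ and ends anywhere. The following proposition does not use the induction hypothesis.

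**Proposition 3.1.** *There is an absolute constant $C_2$ such that the following holds. Suppose that*
$$0<\epsilon\le1/100,\qquad K\ge m^2,\qquad\epsilon^5m\ge C_2\log^2K.$$
*Then for every directed model there are numbers $\lambda\in[\frac12K^{-8\epsilon},1]$ and $F_*$ such that:*

*(i) $P[F\le F_*-x]\le e^{-\lambda x}$ for all $x\ge0$;*

*(ii) with probability at least $e^{-5m}$, some path from $0$ of cost at most $F_*+3/\lambda$ stays in $B(C\sqrt{Km/\lambda})$.*

The hypotheses force $m$ and $K$ to be large. Until the proposition is proved, paths start at $0$, $L=\log K$, and $K^{-1/4}\le\lambda\le1$. A path of cost at most $2K$ has $\sum|\nabla_j\gamma|^2\le6K$, so it stays in $B(3K)$.

Define the tilted law $P_\lambda$ and its relative entropy $\mathcal E(\lambda)$ by
$$\psi(\lambda)=\log Ee^{-\lambda F},\qquad dP_\lambda=e^{-\lambda F-\psi(\lambda)}dP,\qquad\mathcal E(\lambda)=\lambda\psi'(\lambda)-\psi(\lambda).$$
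Let $E_I$ denote integration, under $P$, over the steps in $I$. Put
$$\iota(I)=-\lambda F-\log E_Ie^{-\lambda F}.$$
Given the steps outside $I$, the law $P_\lambda$ has density $e^{\iota(I)}$ with respect to $P$. We have $\iota(I)\le2|I|$ and $\mathcal E(\lambda)=E_\lambda\,\iota((0,K])$.

For $J=(s,t]$, let
$$\zeta_J(\gamma)=\frac{\gamma_t-\gamma_s}{\sqrt{|J|}}.$$

**Lemma 3.2.** *Let $J_1,\dots,J_p$ be disjoint intervals, let $\Pi$ be an orthogonal projection of rank $k$, and let $0<s\le\frac12$. Then*
$$E_\lambda\sup_{H(\gamma)\le2K}\exp\Big(-\lambda(H(\gamma)-F)+\frac{s\lambda}2\sum_i|\Pi\zeta_{J_i}(\gamma)|^2\Big)\le6(1-s)^{-kp/2}.$$

*Proof.* For $\theta=(\theta_i)\in(\Pi\mathbb R^m)^p$, let $g$ start at $0$, have slope $\theta_i/\sqrt{|J_i|}$ on $J_i$, and have slope $0$ elsewhere. Put $z(\gamma)=(\Pi\zeta_{J_i}(\gamma))_i$. By (2.2), the value of $F$ for the potential $V^g$ is
$$F^\theta=\min_\gamma H^\theta(\gamma),\qquad H^\theta(\gamma)=H(\gamma)-\theta\cdot z(\gamma)+\tfrac12|\theta|^2. \tag{3.1}$$
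If $|\theta|^2\le K^3$, then $g$ stays in $B(K^2)$, and (S) gives $Ee^{-\lambda F^\theta}\le e^{1+\psi(\lambda)}$.

Integrate $e^{-\lambda H^\theta(\gamma)}$ against the centered Gaussian law of variance $s/(\lambda(1-s))$ per coordinate. The result is
$$(1-s)^{kp/2}\exp\big(-\lambda H(\gamma)+s\lambda|z|^2/2\big).$$
After normalization, the integrand is a Gaussian law with mean $sz$ and variance $s/\lambda$ per coordinate. When $H(\gamma)\le2K$, its second moment is at most $6K+mK/\lambda\le K^3/2$. So at least half of the integral comes from $|\theta|^2\le K^3$.

On that region, bound $e^{-\lambda H^\theta(\gamma)}$ by $e^{-\lambda F^\theta}$. Then take the supremum over $\gamma$ and the expectation. Since $2e\le6$, the lemma follows. ∎

**Proof of Proposition 3.1.** Put
$$k=\lceil40\epsilon^{-2}L\rceil\le\epsilon m,\qquad r=\sqrt{k/\lambda}\ge1,\qquad\Delta=130r^2\le K.$$
Call a path *$\Delta$-optimal* if its cost is at most $F+\Delta$. Fix $\lfloor m/k\rfloor$ orthogonal projections $\Pi$ of rank $k$ with mutually orthogonal ranges.

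Let $\mathcal A_\Delta(J,\Pi)$ be the event that all $\Delta$-optimal paths $\gamma,\gamma'$ satisfy both
$$|\Pi\zeta_J(\gamma)-\Pi\zeta_J(\gamma')|\le\epsilon r/2 \tag{3.2}$$
and $|\Pi\zeta_J(\gamma)|\le(1-\epsilon)r$.

*Step 1: With $P_\lambda$-probability at least $1-K^{-2}$, the following hold for all intervals and all the chosen projections.*

- (a) Every $\Delta$-optimal path has $|\Pi\zeta_J|\le25r$.
- (b) If $I$ and $I'$ are adjacent, then $\iota(I\cup I')\le\iota(I)+\iota(I')+k$.
- (c) If $\iota(I)\ge300k$, then any two $\Delta$-optimal paths come within distance $3$ of each other at some real time in the closure of $I$.
- (d) $\mathcal A_\Delta(J,\Pi)$ does not occur.

Each statement has at most $K^3$ instances. It suffices to show that each instance fails with probability at most $CK^{-10}$.

For (a), Lemma 3.2 with $s=\frac12$ bounds the failure probability by $6\cdot2^{k/2}e^{130k-625k/4}\le e^{-k}$.

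For (b), let $f=e^{-\lambda F}$. Then
$$e^{\iota(I\cup I')-\iota(I)-\iota(I')}=\frac{E_If\cdot E_{I'}f}{f\cdot E_{I\cup I'}f}.$$
Given the steps outside $I\cup I'$, the two factors in the numerator are independent under $P$. So this ratio has $P_\lambda$-mean one, and the failure probability is at most $e^{-k}$.

For (c) we use the van den Berg–Kesten–Reimer inequality ([R]; see [AGH] for continuous coordinates). It states that on a finite product of standard probability spaces, the probability that Borel events $A$ and $B$ are forced by disjoint sets of coordinates is at most $P[A]P[B]$.

Condition on the steps outside $I$. The variable $F$ depends only on a bounded region of space-time. Cut this region into finitely many small cells. Since $\Delta$-optimal paths have slopes at most $\sqrt{6K}$, we can arrange that no cell meets both tubes of two such paths that stay more than $3$ apart throughout $I$.

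Suppose that two such paths exist and that $\iota(I)\in[t,t+1)$. By (D1), the cells meeting either tube force the event $\{\iota(I)\ge t-\lambda\Delta\}$. By Markov's inequality, this event has conditional $P$-probability at most $e^{\lambda\Delta-t}$. Hence the $P_\lambda$-probability that (c) fails is at most
$$\sum_{t\ge300k}e^{t+1}e^{2(\lambda\Delta-t)}\le5e^{-40k}.$$

For (d), use (3.1) with the single interval $J$. Let $\Theta\subset\Pi\mathbb R^m$ be the set of $\theta$ for which $\mathcal A_{\Delta-2}(J,\Pi)$ holds in the sheared potential. For $\theta\in\Theta$, choose a minimizer $\gamma_\theta$ of $H^\theta$ and put $z_\theta=z(\gamma_\theta)$.

The corresponding sheared path has projected increment $z_\theta-\theta$, so $|z_\theta-\theta|\le(1-\epsilon)r$. It follows that, for every $\theta'$,
$$F^{\theta'}\le H^{\theta'}(\gamma_\theta)\le F^\theta+(1-\epsilon)r|\theta'-\theta|+\tfrac12|\theta'-\theta|^2. \tag{3.3}$$

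Suppose that $\theta,\theta'\in\Theta$ and $|\theta-\theta'|\le10r$. Two applications of (3.3) give $H^\theta(\gamma_{\theta'})\le F^\theta+120r^2$. By (3.2), $|z_\theta-z_{\theta'}|\le\epsilon r/2$, and so $|\theta'-z_\theta|\le r$.

Take a maximal $10r$-separated subset of $\Theta$. By what we have just shown, $\Theta$ is covered by balls of radius $r$ about the corresponding points $z_\theta$, and these centers are at least $8r$ apart. Dilate each ball about its center by the factor $1+\epsilon/2$. The resulting map is injective on $\Theta$ and moves points by at most $\epsilon r/2$.

The Jacobian of this map is at least $\exp(k(\epsilon/2-\epsilon^2/8))$. By (3.3), the map increases $\lambda F^\theta$ by at most $k(\epsilon/2-3\epsilon^2/8)$. Therefore
$$\int_{\Theta\cap B(kr)}e^{-\lambda F^\theta}d\theta\le e^{-\epsilon^2k/4}\int_{B((k+1)r)}e^{-\lambda F^\theta}d\theta.$$

Now take expectations, applying (S) for each fixed $\theta$. If $\mathcal A_\Delta$ holds for the coupled copy of $V$, then $\theta\in\Theta$. The two values of $F$ differ by at most $1$, and the volumes of the two balls have ratio at most $e$. We obtain
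$$P_\lambda[\mathcal A_\Delta(J,\Pi)]\le e^{3-\epsilon^2k/4}\le e^3K^{-10}.$$

*Step 2: Entropy forces large increments.* Let $\mathcal N$ be the largest number of disjoint intervals $J$ on which one and the same minimizer satisfies
$$|\zeta_J|^2\ge(1-4\epsilon)m/\lambda. \tag{3.4}$$
We claim that
$$E_\lambda\mathcal N\ge\frac{100\,\mathcal E(\lambda)}{\epsilon m}-3. \tag{3.5}$$

Work on the event of Step 1. Moving from left to right, cut off successive shortest intervals $I_1,\dots,I_p$ with $\iota(I_i)\ge300k$. A single step has $\iota\le2$, so (b) gives
$$\iota((0,K])\le304k(p+1).$$

Put $p_0=\lceil10^5\epsilon^{-2}\rceil$. Among any $p_0\lceil2L\rceil$ consecutive intervals $I_i$, there are $p_0$ whose lengths agree within a factor $2$. Let $I$ and $I'$ be the first and last of these, and let $J$ run from the left end of $I$ to the right end of $I'$. Then $|I|,|I'|\le2|J|/p_0$.

By (c), any two $\Delta$-optimal paths come within distance $3$ during $I$. By (a), their $\Pi$-projections at the left end of $I$ then differ by at most $3+50r\sqrt{|I|}\le53r\sqrt{|I|}$. The analogous bound holds at the right end of $I'$. Since $106\sqrt{2/p_0}\le\epsilon/2$, (3.2) holds for $J$ and every $\Pi$.

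By (d), some $\Delta$-optimal path has $|\Pi\zeta_J|>(1-\epsilon)r$. By (3.2), every minimizer has $|\Pi\zeta_J|\ge(1-\frac32\epsilon)r$. Summing the squares over the projections gives (3.4).

Different groups of consecutive intervals give disjoint intervals $J$. If $C_2$ is large, then
$$304kp_0\lceil2L\rceil\le C\epsilon^{-4}L^2\le\epsilon m/100.$$
Hence $\mathcal N\ge100\,\iota((0,K])/(\epsilon m)-2$ on the event of Step 1. Off this event we use $\iota((0,K])\le2K$, and (3.5) follows.

*Step 3: A slightly stronger tilt.* Suppose that $\lambda'=(1+8\epsilon)\lambda\le1$. Apply Lemma 3.2 at $\lambda'$, with $\Pi$ the identity and $s=\epsilon$. We have
$$\epsilon(1+8\epsilon)(1-4\epsilon)+\log(1-\epsilon)\ge2\epsilon^2.$$
So a minimizer satisfies (3.4) on $p$ given disjoint intervals with $P_{\lambda'}$-probability at most $6e^{-p\epsilon^2m}$. There are at most $K^{2p}\le e^{p\epsilon^2m/4}$ choices of intervals. It follows that $E_{\lambda'}e^{\epsilon^2m\mathcal N/2}\le e$.

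The relative entropy of $P_\lambda$ with respect to $P_{\lambda'}$ is
$$\int_\lambda^{\lambda'}(\lambda'-t)\psi''(t)\,dt\le8\epsilon\int_\lambda^{\lambda'}t\psi''(t)\,dt\le8\epsilon\,\mathcal E(\lambda').$$
The entropy inequality therefore gives
$$\tfrac12\epsilon^2m\,E_\lambda\mathcal N\le1+8\epsilon\,\mathcal E(\lambda').$$
Combining this with (3.5), we find that
$$\mathcal E(\lambda)\ge m\quad\Longrightarrow\quad\mathcal E((1+8\epsilon)\lambda)\ge3\,\mathcal E(\lambda). \tag{3.6}$$

*Step 4: Conclusion.* Take $\lambda=(1+8\epsilon)^{-\lceil L\rceil}\ge\frac12K^{-8\epsilon}$. If $\mathcal E(\lambda)\ge m$, then (3.6) gives $\mathcal E(1)\ge3^Lm>2K$, which is impossible. So $\mathcal E(\lambda)<m$.

Put $F_*=-\psi(\lambda)/\lambda$. Then (i) is Markov's inequality.

For (ii), write $\iota=\lambda(F_*-F)$, so that $dP_\lambda=e^\iota dP$. We have $P_\lambda[\iota<-3]\le e^{-3}$. Also $E_\lambda\iota_-\le1$, so $E_\lambda\iota_+\le m+1$ and $P_\lambda[\iota>4m+4]\le\frac14$.

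Apply Lemma 3.2 to each interval $(0,t]$, with $\Pi$ the identity and $s=\frac12$. Since $K\le e^m$, minimizers stay in $B(C\sqrt{Km/\lambda})$ with $P_\lambda$-probability at least $0.9$. The event that this occurs and $-3\le\iota\le4m+4$ has $P_\lambda$-probability at least $\frac12$. Its $P$-probability is therefore at least $\frac12e^{-4m-4}\ge e^{-5m}$. ∎

**Proof of Theorem 2.1 for large $m$.** Take
$$\beta=\tfrac12m^{-1/10},\quad\epsilon=\beta/16,\quad D=2^{\lceil m^{0.24}\rceil},\quad u=2C_*/\beta^2,\quad\delta=D^{-\beta/4}.$$
For large $m$ we have $\log D\ge C_*/\beta^2$, and Proposition 3.1 applies to models with $D$ steps. Moreover, $\delta^\beta$ is smaller than any fixed negative power of $m$. Let $N>D$ and assume $(\mathrm H_n)$ for $n<N$. We verify (2.3).

*Coarse-graining.* Put $n=N/D$, $b=m^3a(n)$ and $\rho=\sqrt{nb}$. Cut $(0,N]$ into intervals $I_1,\dots,I_D$ of length $n$. Define $W^\circ_I$ like $W_I$, but using only paths with $\max_t|\bar\gamma_t|\le\rho-1$. Let
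$$\tilde V_j(x,y)=\frac{W^\circ_{I_j}(\rho x,\rho y)-\nu_n}{b},\qquad\text{truncated to }[-1,1].$$
After rescaling time by $n$ and space by $\rho$, this is a directed model with $D$ steps. Properties (D1) and (D2) are immediate. Property (D3) follows from (S) with affine $g$, because $n/K\le1/D$.

On the event $\{U\le u\}$ we have $\Lambda(n',mw(N))\le m$ for all $n'\ge n$. By Lemma 2.2, neither the constraint nor the truncation then matters for endpoints in $B(mw(N))$. So every coarse path $\tilde\gamma$ with $\rho\tilde\gamma$ in this ball satisfies
$$D\nu_n+b\tilde H(\tilde\gamma)=\sum_jG_{I_j}(\rho\tilde\gamma_{j-1},\rho\tilde\gamma_j). \tag{3.7}$$

Take $\lambda$ and $F_*$ from Proposition 3.1 for the coarse model, and put $c_N=D\nu_n+bF_*$. Note that
$$b/\lambda\le2m^3\delta^2a(N). \tag{3.8}$$

*Lower bound on $W_N$.* On $\{U\le u\}$, minimizers for $W_N$ stay in $B(mw(N))$. So $W_N\ge D\nu_n+b\tilde F$ by (3.7). Proposition 3.1(i) gives
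$$P[W_N<c_N-mub/\lambda]\le2e^{-mu}.$$
By (3.8), $mub/\lambda\le ma(N)/10$.

*Upper bound on $W_N$.* Let $R_0=C\sqrt{Dm/\lambda}$ be the radius in Proposition 3.1(ii). Choose at least $e^{6m}$ starting points in $B(CR_0)$ at mutual distances exceeding $2R_0+2$. By (D1) and (D2), the corresponding translates of the event in (ii) are independent and equally likely. So one of them occurs, except with probability at most $\exp(-e^m)$.

Suppose that this happens and that $U\le u$. By (3.7), there is a path on $(0,N]$ of cost at most $c_N+3b/\lambda$. Its positions at multiples of $n$ lie in $B(R_1)$, where
$$R_1^2=C\rho^2R_0^2\le Cm^4\delta^2Na(N)\le w(N)^2.$$

Choose a power of two $n'\in(\delta N/2,\delta N]$. Replace the first and last $n'$ steps of the path by minimizers that start and end at $0$. By Lemma 2.2(i), the cost rises by at most
$$Cm^2a(n')+R_1^2/n'\le C(m^2\delta^\beta+m^4\delta)\,a(N).$$
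Hence $W_N\le c_N+ma(N)/10$.

The total exceptional probability is at most $3e^{-mu}+\exp(-e^m)\le e^{-mu/2}$. This is (2.3). ∎

## 4. Proof of Theorem 2.1 for All $m$

Fix $m$. For a large integer $r$, put
$$s=2^r,\qquad D=s^{4r},\qquad\beta=\frac12-\frac1{4r^2}.$$
Then $a(n)^2N/n\le4a(N)^2$ for $N/D\le n\le N$. Write $X\lesssim Y$ if $X\le r^CY$, with $C$ depending only on $m$.

Let $N>D$, assume $(\mathrm H_n)$ for $n<N$, and in this section let $F=W_N$. We show that, for large $r$,
$$\operatorname{Var}F\le a(N)^2/r. \tag{4.1}$$
Chebyshev's inequality then gives (2.3) for large $r$, since $\beta\ge1/4$.

The idea is that if the Efron–Stein inequality were nearly sharp, then isolated time intervals would carry much of the variance. Shear invariance prevents this.

Let $\gamma$ be a minimizer. Suppose that a second environment differs from the first only over a dyadic interval $I$ with $N/D\le|I|<N$. Reroute $\gamma$ on $I$ and apply Lemma 2.2 in both environments. With primes referring to the second environment, this gives
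$$F'-F\le Ca(|I|)(U+U'+r^2). \tag{4.2}$$

*Step 1: Isolated intervals.* Let $v(n)=\sum_IE\operatorname{Var}_IF$, where $I$ runs over the dyadic intervals of length $n$ and $\operatorname{Var}_I$ is the variance over the steps in $I$. The function $v$ is nonincreasing, and $v(N)=\operatorname{Var}F$. By (4.2), $v(N/D)\lesssim a(N)^2$.

Suppose that (4.1) fails. Then $v(N/D)\lesssim v(N)$. So for large $r$, one of the scales $n=N/s^{4i}$, $1\le i\le r$, satisfies $v(s^4n)\ge0.9\,v(n)$. Fix this $n$ and put $a=a(n)$.

Call the dyadic intervals of lengths $n$, $sn$ and $s^4n$ *blocks*, *groups* and *windows* respectively. For a block $I$, let $\mathcal O$ be generated by the steps outside its window, and put
$$f_I=E[F\mid\omega_I,\mathcal O]-E[F\mid\mathcal O].$$
By (4.2), $\|f_I\|_4\lesssim a$.

Consider the orthogonal (Hoeffding) decomposition $F=\sum_SF_S$ over sets $S$ of blocks. The sum $v(n)$ counts $\|F_S\|_2^2$ once for each block in $S$. The sum $v(s^4n)$ counts it once for each window that meets $S$. The sum $\sum_I\|f_I\|_2^2$ counts it once for each window that meets $S$ in exactly one block. Therefore
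$$\sum_I\|f_I\|_2^2\ge2v(s^4n)-v(n)\ge0.8\,a(N)^2/r. \tag{4.3}$$

We contradict (4.3), for large $r$, by showing that its left side is $\lesssim s^{-1/48}a(N)^2$. Blocks within distance $s^2n$ of an end of their window contribute $\lesssim s^{-2}a(N)^2$. So it suffices to prove that every group $\Gamma$ at distance at least $s^2n$ from both ends of its window satisfies
$$\frac1s\sum_{I\subset\Gamma}\|f_I\|_2^2\lesssim s^{-1/48}a^2. \tag{4.4}$$

*Step 2: Approximate translation invariance.* Let $I\subset\Gamma$, and let $\tau$ translate $\omega_I$ by $w(sn)e_1$. Let $g$ equal $w(sn)e_1$ on $I$ and fall linearly to $0$ over $s^2n$ steps on each side. By (2.2),
$$F(V^g)+F(V^{-g})\le2F+\sum_j|\nabla_jg|^2\le2F+2ms^{-1/2}a.$$
Condition on $\omega_I$ and $\mathcal O$. Use (D2) on $I$ and (S) on the two ramps. Since $a\ge s$, we obtain
$$f_I\circ\tau+f_I\circ\tau^{-1}-2f_I\le\kappa:=Cs^{-1/2}a.$$

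The function $h_I=\max(-f_I,0)$ then satisfies $2h_I-h_I\circ\tau-h_I\circ\tau^{-1}\le\kappa$. Multiply by $h_I$ and use that $\tau$ preserves the law. This gives
$$E[(h_I\circ\tau-h_I)^2\mid\mathcal O]\le\kappa\,E[h_I\mid\mathcal O]. \tag{4.5}$$

Cut $\mathbb R^m$ into bands of width $w(sn)$ perpendicular to $e_1$, indexed by $i\in\mathbb Z$. Starting from $\mathcal O$, reveal $\omega_I$ band by band in increasing order. Let $d_{I,i}$ be the resulting martingale differences of $h_I$, and put $\sigma_{I,i}^2=E[d_{I,i}^2\mid\mathcal O]$.

Since $\tau$ shifts the bands by one, (4.5) gives
$$\sum_i(\sigma_{I,i+1}-\sigma_{I,i})^2\le\kappa E[h_I\mid\mathcal O].$$
Also $\sum_i\sigma_{I,i}^2\le E[h_I^2\mid\mathcal O]$. By the Cauchy–Schwarz inequality,
$$\sup_i\sigma_{I,i}^2\le\sum_i|\sigma_{I,i+1}^2-\sigma_{I,i}^2|\le2\kappa^{1/2}E[h_I^2\mid\mathcal O]^{3/4}.$$
Hence $E\sum_i\sigma_{I,i}^4\lesssim s^{-1/4}a^4$. Burkholder's inequality gives $E\sum_id_{I,i}^4\lesssim a^4$.

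Put $X_i=\sum_{I\subset\Gamma}d_{I,i}$. Given $\mathcal O$, its $s$ summands are independent and centered. Therefore
$$\sum_iEX_i^4\le\sum_{I,i}Ed_{I,i}^4+3s\sum_{I,i}E\sigma_{I,i}^4\lesssim s^{7/4}a^4. \tag{4.6}$$

*Step 3: Few bands matter.* Use a superscript $i$ for quantities computed after resampling band $i$ over $\Gamma$. The variable $X_i$ has mean zero over this part of the environment. So exchangeability gives
$$\sum_{I\subset\Gamma}Eh_I^2=-\sum_{I\subset\Gamma}E[f_Ih_I]=-\sum_iE[FX_i]\le\sum_iE\big[(F^i-F)_+|X_i-X_i^i|\big]. \tag{4.7}$$

Let $B_i$ be the event that the tube around $\gamma$ meets band $i$ over $\Gamma$. By (D1) and (4.2),
$$(F^i-F)_+\le Cs^{1/2}a\,(U+U^i+r^2)\mathbf 1_{B_i}.$$
By Lemma 2.2(iii), at most $C(U+r^2)^{1/2}$ of the events $B_i$ occur, and $B_i$ requires $|i|\le CD\sqrt U$. In particular, $\sum_iP[B_i]^{1/2}\le CD$. Splitting according to whether $U^i\le Cr^2$, we get
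$$E[(U^i)^{4/3}\mathbf 1_{B_i}]\le r^CP[B_i]+D^{-1}P[B_i]^{1/2}.$$
Altogether,
$$\sum_iE(F^i-F)_+^{4/3}\lesssim(s^{1/2}a)^{4/3}.$$

Hölder's inequality in (4.7), together with (4.6), now yields
$$\sum_{I\subset\Gamma}Eh_I^2\lesssim s^{1/2}a\cdot s^{7/16}a=s^{15/16}a^2.$$
Finally, $f_I$ is centered, so $\|f_I\|_1=2Eh_I$. Hence
$$\|f_I\|_2^2\le\|f_I\|_1^{2/3}\|f_I\|_4^{4/3}\lesssim(Eh_I^2)^{1/3}a^{4/3}.$$
Averaging over $I\subset\Gamma$ and using Jensen's inequality proves (4.4). ∎

## 5. Technical Lemmas

**Proof of Lemma 2.2.** Consider a dyadic interval $I$ of length $n<N$ and two balls of radius $w(n)$ centered in $B(K^2)$. Let $Y$ be the supremum of $|W_I-\nu_n|$ over the product of the balls. By $(\mathrm H_n)$ and (S),
$$Ee^{Y/a(n)}\le e^{m+1}. \tag{5.1}$$

Let $U\ge1$ be the least number for which (i) holds, with a large constant $C_1$, for all $x,y\in B(K^2)$ and $R=\max(|x|,|y|)$. The set $B(e^{i+1}w(N))\cap B(K^2)$ is covered by $(Ce^iN/n)^m$ of our balls. Hence
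$$P[U>u]\le\sum_{n<N}\sum_{i\ge0}\frac Nn\Big(Ce^i\frac Nn\Big)^{2m}e^{m+1-C_1m(u+\log(N/n)+i)}\le e^{-mu}.$$

For (ii), put $R'=\max_t|\gamma_t|\le K^2$. For a dyadic $J\subset I$, let $\delta_J$ be the position of $\gamma$ at the midpoint of $J$ minus the average of its positions at the ends of $J$. In (2.1), compare the minimizing $z$ with $(x+y)/2$ and apply (i). This gives
$$|\delta_J|\le Cw(|J|)\Lambda(|J|,R')^{1/2}. \tag{5.2}$$
Summing over a nested sequence of intervals $J$ gives $|\bar\gamma_t|\le Cw(n)\Lambda(n,R')^{1/2}$. In particular,
$$R'\le R+Cw(N)\big(U+\log(1+R'/w(N))\big)^{1/2}.$$
This implies $\Lambda(n,R')\le C\Lambda(n,R)$, which proves (ii).

For (iii), note that passing from $J$ to one of its halves changes the mean slope of $\gamma$ by $2|\delta_J|/|J|$. The mean slope on $(0,N]$ is zero. The ratio $w(n)/n$ decreases by a factor of at least $2^{1/4}$ when $n$ doubles. So (5.2) bounds the displacement of $\gamma$ across $I$ by $Cw(n)(U+\log(N/n))^{1/2}$. Together with (ii), this gives (iii). ∎

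**Proof of Lemma 2.3.** First let $n=N/2$, and let $I_1,I_2$ be the halves of $(0,N]$. Put
$$Z_1=\sup\Big\{|W_{I_1}(x,z)-\nu_n|-\frac{|z|^2}{4n}:x\in B(2w(n)),\ z\in B(K^2)\Big\}.$$
Define $Z_2$ in the same way from $W_{I_2}(z,y)$. Group the points $z$ according to the integer part $i$ of $|z|/w(n)$. Then (5.1) gives
$$Ee^{Z_1/a(n)}\le\sum_{i\ge0}(C(i+1))^{2m}e^{m+1-mi^2/4}\le e^{Cm},$$
and the same bound holds for $Z_2$.

Since $w(N)\le2w(n)$, identity (2.1) shows that
$$|W_{(0,N]}(x,y)-2\nu_n|\le Z_1+Z_2+4ma(n)\qquad\text{for }x,y\in B(w(N)).$$
The variables $Z_1$ and $Z_2$ are independent. Markov's inequality therefore gives $|\nu_N-2\nu_n|\le Cma(n)$, and then
$$E\exp\big(2^\beta Y_N/a(N)\big)\le e^{C_3m} \tag{5.3}$$
for an absolute constant $C_3\ge1$.

Now assume (2.3). Put $u=4C_3/\beta$, $j=\lceil C_4/\beta^2\rceil$ and $n=2^{-j}N$. Suppose that $U\le u$. Minimizers with endpoints in $B(w(N))$ then stay in $B(C\sqrt u\,w(N))$.

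Move one endpoint by at most $4^{-j}w(N)$, and reroute the adjacent $n$ steps. By Lemma 2.2(i), $W_{(0,N]}$ changes by at most
$$Cm\,a(N)\big(2^{-j\beta}(u+j)+2^{-j}\sqrt u\big).$$
This is at most $ma(N)/20$ if the absolute constant $C_4$ is large.

Take a $4^{-j}w(N)$-net of $B(w(N))$. It has at most $e^{Cm/\beta^2}$ pairs of points. By (S) and (2.3), each pair satisfies $|W_{(0,N]}-c_N|\le ma(N)/10+1$, except with probability $e^{-C_*m/\beta^2}$. Also $|\nu_N-c_N|\le ma(N)/10$. For large $C_*$, a union bound gives
$$p:=P[Y_N>ma(N)/2]\le e^{-2C_3m/\beta}.$$

Finally, $1-2^{-\beta}\ge\beta/2$. Hölder's inequality and (5.3) give
$$Ee^{Y_N/a(N)}\le e^{m/2}+e^{C_3m}p^{\beta/2}\le e^{m/2}+1\le e^m.\qquad∎$$

The last lemma concerns Euclidean FPP. The summation of angles in its proof is the argument of Newman [N] and of [HoN2, Lemma 2.7].

**Lemma 5.1.** *Let $\sigma$ be admissible, let $\eta>0$ be small, and write $\mathcal R(x,y)=T(x,y)-\mu|x-y|$. The following hold w.o.p.*

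*(i) For $x,y\in B(\ell^2)$ we have $|\mathcal R(x,y)|\le\ell^\eta(1+|x-y|)^\sigma$ and $|q(x)-x|\le\ell^\eta$. Geodesic links with an endpoint in $B(\ell^2)$ have length at most $\ell^\eta$.*

*(ii) If $x,y\in B(\ell^{3/2})$ and $|x-y|\ge\ell^{4\eta}$, then every particle $p$ of $M(x,y)$ satisfies*
$$|x-p|+|p-y|\le|x-y|+C\ell^\eta|x-y|^\sigma.$$

*(iii) If $x,x',y\in B(3\ell)$, $|x-x'|\le t$ and $\ell^{4\eta}\le t\le|x-y|^{2/3}$, then*
$$|\mathcal R(x',y)-\mathcal R(x,y)|\le C\ell^\eta t^{2/3}.$$

*Proof.* W.o.p. every point of $B(2\ell^2)$ has a particle within distance $\ell^{\eta/(4\alpha)}$. Points of this ball at bounded distance from each other then have passage time at most $C\ell^{\eta/4}$. By the triangle inequality, this settles pairs at distance $O(\ell^{\eta/4})$ and reduces the other pairs to lattice points. For those, use admissibility with $\eta/10$ and a union bound. The bound on links is (1.2). This proves (i).

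For (ii), first let $p\in B(\ell^2)$ and put $S=|x-p|+|p-y|$. Since $T(x,p)+T(p,y)=T(x,y)$, part (i) gives
$$\mu(S-|x-y|)\le3\ell^\eta(1+S)^\sigma.$$
This forces $S\le2|x-y|$, and the stated bound follows. Because links are short, the geodesic cannot then leave $B(\ell^2)$.

For (iii), put $t'=t^{4/3}$. For each $i\ge0$ with $2^{i+1}t'\le|x-y|$, let $p_i$ be the first particle of $M(x,y)$ at distance at least $2^it'$ from $x$. Append $y$ to this sequence.

Apply (ii) to the particle $p_i$ of $M(x,p_{i+1})$, and use $\sigma\le\frac12$. The angle between $p_i-x$ and $p_{i+1}-x$ is then at most $C\ell^{\eta/2}(2^it')^{-1/4}$. Summing these angles shows that $p=p_0$ is within $C\ell^{\eta/2}t$ of $[x,y]$, and hence also of $[x',y]$. As $p$ is at distance at least $t'/2$ from both $x'$ and $y$,
$$|x'-p|+|p-y|-|x'-y|\le C\ell^\eta t^2/t'=C\ell^\eta t^{2/3}.$$

Now $T(x',y)-T(x,y)\le T(x',p)-T(x,p)$. Apply (i) to the right side and use $|x-p|\ge|x-y|-|p-y|$. This gives $\mathcal R(x',y)-\mathcal R(x,y)\le C\ell^\eta t^{2/3}$. Exchanging $x$ and $x'$ completes the proof. ∎
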